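# The mean-field limit for Vlasov–Maxwell with charges of radius $N^{-1/2+\sigma}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional relativistic Vlasov–Maxwell system from $N$ smeared charges with independent initial data and radius $\varepsilon=N^{-\gamma}$, for every $0<\gamma<1/2$. The best previous range was $\gamma<1/12$. All trajectories converge, and the electromagnetic field converges uniformly, with explicit rates. The exponent $1/2$ is optimal for uniform convergence of the field. With high probability, Golse's stability estimate holds with a constant independent of the radius.

## 1. Setting and results

### 1.1 The models

Write $z=(x,\xi)\in\mathbb R^6$, $v(\xi)=\xi/\sqrt{1+|\xi|^2}$, $F=(E,B)$ and $\Lambda(\xi)F=E+v(\xi)\times B$. We say that $F$ has *sources* $(\rho,j)$ if
$$\partial_tE-\operatorname{curl}B=-j,\quad \partial_tB+\operatorname{curl}E=0,\quad \operatorname{div}E=\rho,\quad \operatorname{div}B=0.$$
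The Vlasov–Maxwell system is
$$\partial_tf+v\cdot\nabla_xf+\Lambda(\xi)F\cdot\nabla_\xi f=0,\qquad F\text{ has sources }\int(1,v)f\,d\xi. \tag{VM}$$
The data are a bounded, compactly supported probability density $f^{in}$ and a bounded field $F^{in}$ satisfying the divergence constraints.

Fix an even $\chi\ge0$ in $C_c^\infty(B(0,1))$ with integral $1$. Put $\chi_\varepsilon=\varepsilon^{-3}\chi(\cdot/\varepsilon)$ and $\theta_\varepsilon=\chi_\varepsilon*\chi_\varepsilon$. The *regularized solution* $(f_\varepsilon,F_\varepsilon)$ solves (VM) with the sources and the initial field convolved with $\theta_\varepsilon$. Its characteristic starting at $z$ is $\bar Z(t;z)=(\bar X,\bar\xi)(t;z)$.

Given $z_1,\dots,z_N$, write $\bar Z_i=\bar Z(\cdot\,;z_i)$. For a family $g=(g_z)$ put
$$\operatorname{Fl}(g)=\frac1N\sum_jg_{z_j}-\int g_zf^{in}(z)\,dz .$$
Let $\mathsf C_z$ be the electrostatic field of the charge $\theta_\varepsilon(\cdot-x)$, where $z=(x,\xi)$. The particles $Z_i=(X_i,\xi_i)$ and their field $F^N$ solve
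$$\begin{gathered}\dot X_i=v(\xi_i),\qquad \dot\xi_i=\Lambda(\xi_i)F^N(t,X_i),\qquad Z_i(0)=z_i,\\ F^N\text{ has sources }\frac1N\sum_j(1,v(\xi_j))\,\theta_\varepsilon(x-X_j),\qquad F^N(0)=\theta_\varepsilon*F^{in}+\operatorname{Fl}(\mathsf C).\end{gathered}\tag{1}$$
Self-interaction is included. Let $f^N(t)=\frac1N\sum_i\delta_{Z_i(t)}$.

For electrostatic $F^{in}$, these are Golse's regularized equation and particle system in field form, and both are globally well posed [G, Prop. 4.1, Thm. 5.1]. A general $F^{in}$ adds a given free field with bounded derivatives, which does not affect the Picard iteration used there. We write $\operatorname{dist}$ for the transport distance with cost $\min(1,|z-z'|)$.

### 1.2 Previous results

Golse [G] proved
$$\operatorname{dist}(f^N(t),f_\varepsilon(t))\le C(T,\varepsilon)\operatorname{dist}(f^N(0),f^{in}),\qquad t\le T,$$
and deduced uniform convergence of the fields for fixed $\varepsilon$. His constant is exponential in a negative power of $\varepsilon$.

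To my knowledge, the best subsequent result is due to Lazarovici [L]. For independent initial data he allows $\varepsilon\ge N^{-\gamma}$ with $\gamma<1/12$. He assumes that the spatial densities of the $f_\varepsilon$ are bounded uniformly in $\varepsilon$, and obtains no rate of convergence to (VM) itself.

For the simpler three-dimensional Vlasov–Poisson system, the known ranges are $\gamma<1/3$ (Lazarovici–Pickl [LP]), $\gamma<7/18$ (Grass [Gr]) and $\gamma<5/12$ (Feistl-Held–Pickl [FP]). The recent results without cut-off [DJ, NN] do not reach the three-dimensional Coulomb force.

### 1.3 New results

We use the hypothesis
$$f^{in}\le C_0,\qquad \operatorname{supp}f^{in}\subset\Omega:=\{|z|\le C_0\},\qquad \sup_{0\le t\le T}\|F_\varepsilon(t)\|_{W^{1,\infty}}\le C_0. \tag{H}$$
It is derived from Lazarovici's assumptions in [L, §6]. Theorem 2 shows that it holds automatically for smooth solutions of (VM).

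**Theorem 1.** *Let $T,C_0,\sigma,A>0$. There are $C$ and $N_0$, depending only on these numbers and on $\chi$, with the following property. Let $N\ge N_0$ and $N^{-1/2+\sigma}\le\varepsilon\le1$, and assume (H). Let the $z_i$ be independent with law $f^{in}$. Then, with probability at least $1-N^{-A}$, for all $t\in[0,T]$,*
$$\max_i|Z_i-\bar Z_i|(t)\le N^{-1/4},\qquad \Big(\frac1N\sum_i|Z_i-\bar Z_i|^2(t)\Big)^{1/2}\le N^{-1/2+\sigma},\tag{2}$$
$$\|F^N(t)-F_\varepsilon(t)\|_{L^\infty(\mathbb R^3)}\le N^{-1/2+\sigma}+C\sqrt{\frac{\log N}{N\varepsilon}}+C\frac{\log^2N}{N\varepsilon^2},\tag{3}$$
$$\operatorname{dist}(f^N(t),f_\varepsilon(t))\le C\operatorname{dist}(f^N(0),f^{in}).\tag{4}$$

**Theorem 2.** *Let $F^{in}\in C_b^\infty$, and let $(f,F)$ solve (VM) with $f\in C_c^\infty([0,T]\times\mathbb R^6)$. Then (H) holds with $C_0$ independent of $\varepsilon\in(0,1]$. Moreover, Theorem 1 holds with $(f,F)$ and its characteristics in place of $(f_\varepsilon,F_\varepsilon)$ and its characteristics, after adding $C'\varepsilon^2$ to each right-hand side. Here $C'$ depends only on the solution, $T$ and $\chi$.*

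Smooth solutions persist as long as their momentum support stays bounded [GS]. The preprint [O, Thm. 1.1] states that they exist for all $T$ whenever $f^{in}\in C_c^\infty$ and $F^{in}\in C_b^\infty\cap L^2$. With that result, Theorem 2 applies to all such data and all $T$. Our proofs do not use it.

**Proposition 3 (optimality).** *In the setting of Theorem 2, for every initial configuration and every $t\le T$,*
$$\|E^N(t)-E(t)\|_\infty\ge\frac1{16\pi N\varepsilon^2}-C\varepsilon .$$

*Proof.* The ball of radius $2\varepsilon$ about $X_1(t)$ contains charge at least $1/N$ for $E^N$, and at most $C\varepsilon^3$ for $E$. Apply Gauss's law. ∎

Thus uniform convergence of the fields fails for $\varepsilon=N^{-\gamma}$ with $\gamma\ge1/2$. I make no claim about weak convergence of $f^N$ in that range.

### 1.4 Method

We compare the particles with independent characteristics, as in [BP, LP], and use the logarithmic weighting of positions against momenta from [LP]. Classifying particles by their mean-field encounters is due to Grass [Gr], who used two classes. The paper [FP] uses three and suggests using more. Averaging over short time windows goes back to [HJ].

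The new ingredients are the following.

* Each particle receives its own tolerance $r_i$, defined through chains of encounters. Particles with large tolerance are shown to be sparse in every collision tube (§3).
* An occupation-time estimate holds for *all* curves within these tolerances (§4).
* Groups of particles that stay close in phase space are controlled by a discrete maximum principle, based on the balance of action and reaction (§7).

The radiation terms are integrated by parts along the particle paths.

## 2. Conventions and geometry

In §§2–7 we assume (H) and fix $\sigma\in(0,1/10]$ and an integer $k\ge2A+4$. Put
$$h=N^{-1/2+\sigma}\le\varepsilon,\qquad R=N^{-1/4},\qquad L=(R/h)^{1/n_0},\qquad r_*=RL^{-2k^2},$$
where the fixed integer $n_0$ is so large that $L^{4k^2+2}\le N^\sigma$. The *levels* are the numbers $h,Lh,\dots,L^{n_0}h=R$. There are $O(1)$ levels, $r_*$ is a level larger than $h$, and
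$$N^{1/2}h\ge L^2,\qquad Nhr_*^2\ge L^2.\tag{5}$$

Set $\lambda=(\log N)^{2/3}$ and $\omega(t)=e^{\lambda(t-T)}$. Since $L$ is a positive power of $N$,
$$L^{-1}\log^pN=o(\omega(0))\quad\text{for every fixed }p.\tag{6}$$

Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $T,C_0,\sigma,A,\chi$, and $N$ is large. "With high probability" (w.h.p.) means outside an event of probability $O(N^{-A-1})$. A *dyadic* number is one of the form $2^mh$ with $m\ge0$ an integer.

We use Bernstein's inequality in the following form. If the $\eta_j$ are independent and $|\eta_j|\le m$, then for every fixed $p$, with probability at least $1-N^{-p}$,
$$\Big|\sum(\eta_j-\mathbb E\eta_j)\Big|\le C_p\Big(\big(\log N\sum\mathbb E\eta_j^2\big)^{1/2}+m\log N\Big).$$
If also $\eta_j\ge0$, this gives $\sum\eta_j\le C_p'(\sum\mathbb E\eta_j+m\log N)$. Polynomially many such bounds hold simultaneously w.h.p.

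By (H), for $t\in[0,T]$ the map $z\mapsto\bar Z(t;z)$ on $\Omega$ is uniformly bounded and bi-Lipschitz. It also preserves volume. Hence $f_\varepsilon$ has bounded spatial density, and Maxwell's equations show that $F_\varepsilon$ is Lipschitz in $t$ as well.

For $z,z'\in\Omega$ put
$$d(z,z')=\min_{0\le s\le T}|\bar X(s;z)-\bar X(s;z')|,\qquad d_{ij}=d(z_i,z_j),\qquad w_{ij}=|z_i-z_j|.$$
For $z_0\in\Omega$, $a\in\mathbb R^3$, a closed interval $J\subset[0,T]$ and $b,w>0$, define the *tube*
$$\mathcal T(z_0,a,J,b,w)=\Big\{z\in\Omega:\ |z-z_0|\le w,\ \min_{s\in J}|\bar X(s;z)-\bar X(s;z_0)-a|\le b\Big\},$$
and put $V=b^2(b+w|J|)$. The next lemma is a version of the encounter estimates of [Gr].

**Lemma 4.** *(a) We have $|\mathcal T|\lesssim w^3V$, and $|\mathcal T\cap Q|\lesssim u^3V$ for every cube $Q$ of side $u$.*

*(b) For $z\in\Omega$, we have $|\{z'\in\Omega:d(z,z')\le b,\ |z-z'|\le w\}|\lesssim b^2w^4$.*

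*(c) There is $c>0$ with the following property. Let $z,z'\in\Omega$ and $w=|z-z'|>0$. Let $Y$ be a $C^1$ curve on $[0,t_1]\subset[0,T]$ within $cw$ of $\bar Y=\bar X(\cdot\,;z)-\bar X(\cdot\,;z')$ in $C^1$ norm. Then $|\{s:|Y(s)|\le b\}|\lesssim b/w$ for all $b>0$.*

*Proof.* (a) Split $J$ into at most $1+w|J|/b$ intervals of length at most $b/w$. Relative speeds are $O(w)$, so each $z\in\mathcal T$ satisfies the position constraint, with $Cb$ in place of $b$, at the left endpoint of one of them. At that time the momenta lie in a ball of radius $Cw$, or $Cu$ if $z\in Q$. Now use preservation of volume.

(b) If $b\le w$, use (a). Otherwise the volume is $O(w^6)$.

(c) For a suitable $c$ we have $|\bar Y|+|\dot{\bar Y}|\ge8cw$. Also $|\dot{\bar Y}|+|\ddot{\bar Y}|\lesssim w$. So $[0,T]$ splits into $O(1)$ intervals, on each of which either $|\bar Y|\ge2cw$, or $e\cdot\dot{\bar Y}\ge2cw$ for a fixed unit vector $e$. The same alternative holds for $Y$ with $cw$. This proves the claim for $b<cw$, and otherwise it is trivial. ∎

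## 3. Individual tolerances

For levels $h<r\le r'$ put $u(r)=N^{-1/2}/r$ and
$$\mathcal N(z;r,r')=\{z'\in\Omega:\ |z-z'|\le u(r),\ \ d(z,z')\,|z-z'|\le4r'u(r)\}.$$
This relation is symmetric in $z,z'$ and increasing in $r'$. On the shell $|z-z'|\asymp2^{-m}u(r)$ it forces $d\lesssim2^mr'$. Summing Lemma 4(b) over $m\ge0$ gives
$$N|\mathcal N(z;r,r')|\lesssim Nr'^2u(r)^4=\frac{r'^2}{Nr^4}.\tag{7}$$

Let $\Pi\subset\Omega$ be finite and let $r>h$ be a level. We say that $z\in\mathcal B_r(\Pi)$ if there are distinct points $z=y_0,y_1,\dots,y_m$ of $\Pi$, with $m\ge1$, and levels
$$r\le q_0<q_1<\dots<q_{m-1}=q_m$$
such that $y_{l+1}\in\mathcal N(y_l;q_l,q_{l+1})$ for $0\le l<m$. We call this a *chain*. The set $\mathcal B_r(\Pi)$ increases with $\Pi$ and decreases with $r$.

For distinct $z,z'\in\Pi$ and levels $h<r\le r'$ we have
$$z'\in\mathcal N(z;r,r')\ \text{ and }\ \big(r'=r\text{ or }z'\in\mathcal B_{r'}(\Pi)\big)\quad\Longrightarrow\quad z\in\mathcal B_r(\Pi).\tag{8}$$
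For $r'=r$ this is the definition with $m=1$. Otherwise take a chain for $z'$. If it avoids $z$, prepend $z$. If $z=y_l$ with $l<m$, use its tail. If $z=y_m$, reverse its last step.

Write $\mathcal B_r=\mathcal B_r(\{z_1,\dots,z_N\})$.

**Lemma 5.** *W.h.p. there are a partition of $\{1,\dots,N\}$ into groups of size at most $k$, and levels $r_i$ constant on each group, with the following properties. Here $G(i)$ is the group of $i$.*

* *(R1) If $r_i>h$, then $z_i\in\mathcal B_{r_i}$.*
* *(R2) If $j\in G(i)\setminus\{i\}$, then $r_i\ge r_*$ and $w_{ij}\le r_i/L$.*
* *(R3) If $j\notin G(i)$, then $w_{ij}\ge L\max(r_i,r_j)$.*
* *(R4) If $j\notin G(i)$, $b\ge h$ and $d_{ij}\le b+r_i+r_j$, then $Nr_i\,b\,w_{ij}\ge L$.*

*Proof.* Join $i$ and $j$ when $w_{ij}\le R$. A component with more than $k$ vertices contains $k+1$ points within $kR$ of one of them. This has probability $O(N^{k+1}R^{6k})=O(N^{1-k/2})$, so we may assume that it does not occur.

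A component with at least two vertices has fewer than $k^2$ mutual distances. Hence there is $r\in\{L^{2m}r_*:0\le m<k^2\}$ such that none of them lies in $(r/L,Lr]$. On this component, $w_{ij}\le r/L$ is an equivalence relation. Take its classes as groups, and set $r_i=r$ on the component. Every point of the component has a neighbour within $R=u(R)$, and so belongs to $\mathcal B_R$.

An isolated vertex $i$ forms its own group. Let $r_i$ be the largest level $r\in(h,r_*]$ with $z_i\in\mathcal B_r$, or $h$ if there is none.

All the $r_i$ are at most $R/L^2$, so (R1)–(R3) hold. If $r_i\ge r_*$, then (R4) follows from (R3) and (5).

If $r_i<r_*$, put $r=Lr_i$ and $r'=\max(r,r_j)$. Then $z_i\notin\mathcal B_r$, so (8) and (R1) give $z_j\notin\mathcal N(z_i;r,r')$. We claim that $bw_{ij}\ge hu(r)$. This is clear if $w_{ij}>u(r)$. Otherwise $d_{ij}w_{ij}>4r'u(r)$, hence $d_{ij}>4r'$ and $b\ge d_{ij}/2$, and the claim follows. Finally $Nr_ihu(r)=N^{1/2}h/L\ge L$. ∎

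Put $\pi(h)=1$, and $\pi(r)=1/(Nr^2)$ for levels $r>h$.

**Lemma 6.** *W.h.p., for every level $r$ and every tube with $b,w\ge h$,*
$$\#\{j:r_j=r,\ z_j\in\mathcal T\}\lesssim N\min(w^3,\pi(r))\,V+\log^2N.$$

*Proof.* All characteristics stay in a bounded set, so it suffices to consider $b,w,|a|\lesssim1$. Round $z_0$, $a$ and the endpoints of $J$ to nets of mesh $h$, and enlarge $b,w$ by bounded factors to dyadic values. This places $\mathcal T$ inside one of polynomially many deterministic tubes, with comparable $w$ and $V$. It therefore suffices to treat a fixed tube with failure probability $O(N^{-p})$, for arbitrary $p$.

Bernstein's inequality and Lemma 4(a) give $\#\{j:z_j\in\mathcal T\}\lesssim Nw^3V+\log N$. By (R1), it remains to prove, for $r>h$, that
$$\#(\mathcal B_r\cap\mathcal T)\lesssim N\pi(r)V+\log^2N.\tag{9}$$

Extend the sample to an infinite independent sequence, and let $\Pi$ consist of its first $N'$ points, where $N'$ is an independent Poisson variable of mean $2N$. Then $\Pi$ is a Poisson process of intensity $2Nf^{in}$. It contains the sample except with exponentially small probability, so we may prove (9) for $\mathcal B_r(\Pi)$.

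By the Poisson moment formula and (7), the expected number of chains with given levels that start in $\mathcal T$ is at most a constant times
$$N|\mathcal T|\prod_{l<m}\frac{q_{l+1}^2}{Nq_l^4}=N|\mathcal T|\,\frac{q_m^2}{q_0^2}\prod_{l<m}\frac1{Nq_l^2}\le\frac{N|\mathcal T|}{Nq_0^2}.$$
Here we used $q_m=q_{m-1}$ and $Nq_l^2\ge1$. There are $O(1)$ sequences of levels. Hence $\mathbb E\,\#(\mathcal B_r(\Pi)\cap\mathcal T)\lesssim N\pi(r)V$.

Tile $\mathbb R^6$ by cubes $Q$ of side $u=u(r)$, and put $n_Q=\#(\mathcal B_r(\Pi)\cap\mathcal T\cap Q)$. Polynomially many cubes meet $\Omega$. A chain has length at most $\sum_{l<m}u(q_l)\le2u$. So $n_Q$ depends only on the points of $\Pi$ in the concentric cube of side $5u$, and the $n_Q$ split into $5^6$ families of independent variables.

By Lemma 4(a) and the Poisson tail bound, with the required probability all the $n_Q$ are at most $m_0=C(Nu^3V+\log N)$. Bernstein's inequality for $\min(n_Q,m_0)$, applied in each family, gives
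$$\sum_Qn_Q\lesssim N\pi(r)V+Nu^3V\log N+\log^2N.$$
Since $u^2=\pi(r)$ and $u\log N\le N^{-\sigma}\log N\le1$, this proves (9). ∎

## 4. Curves within the tolerances

We work on the events of Lemmas 5 and 6. Call $C^1$ curves $Y_1,\dots,Y_N$ on $[0,t_1]\subset[0,T]$ *admissible* if
$$|Y_j-\bar X_j|\le r_j,\qquad|\dot Y_j-\dot{\bar X}_j|\le r_j .$$
Write $Y_{ij}=Y_i-Y_j$. The curves may depend on the sample in any way, and the $\bar X_j$ themselves are admissible.

**Lemma 7.** *We have $\frac1N\sum_jr_j^2\lesssim h^2$. For admissible curves, $t\le t_1$, $x\in\mathbb R^3$ and $\varrho_j=|x-Y_j(t)|+\varepsilon$,*
$$\frac1N\sum_j\varrho_j^{-2}\lesssim1,\qquad \frac1N\sum_jr_j\varrho_j^{-3/2}\lesssim h,\qquad \frac1N\sum_j\frac{r_j+\min(1,r_j/\varrho_j)}{\varrho_j^2}\lesssim h\log N+\frac{\log^2N}{N\varepsilon^2}.$$

*Proof.* For $b\ge h$, apply Lemma 6 with $J=\{t\}$, $w=2C_0$ and radius $b+r$. Since $N\pi(r)r^3\le1$ for $r>h$, and all the curves stay in a fixed ball, we get
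$$\frac1N\#\{j:r_j=r,\ |x-Y_j(t)|\le b\}\lesssim\pi(r)\min(b,1)^3+\frac{\log^2N}N .$$
In particular, $O(r^{-2})$ particles have a given level $r>h$. This gives the first claim. The others follow by summing over dyadic $b\ge\varepsilon$ and over the levels, using $r\pi(r)\le h$, $\log^2N\le Nh^2$ and $R\log^2N\le Nh^{5/2}$. ∎

Partition $[0,T]$ into $\lceil\lambda\rceil$ equal intervals, called *blocks*.

**Lemma 8 (occupation times).** *For admissible curves, every $i$, every level $r$, every $b\ge h$ and every block $I$,*
$$\frac1N\sum_{j\notin G(i),\ r_j=r}\big|\{s\in I\cap[0,t_1]:|Y_{ij}(s)|\le b\}\big|\lesssim\tilde\pi(r)\max(b,r)^2\,b\,|I|+\frac{b^2r_i\log^3N}{L},$$
*where $\tilde\pi(h)=1$ and $\tilde\pi(r)=\pi(r)\log N$ for $r>h$.*

*Proof.* Fix a dyadic $w$, and consider the terms with $w/2<w_{ij}\le w$. Only $O(\log N)$ values $w\lesssim1$ occur. If one of these terms is nonzero, then $d_{ij}\le b+r_i+r$ for that $j$. By (R3) and (R4) we may therefore assume
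$$w\ge L\max(r_i,r),\qquad Nr_ibw\ge L.\tag{10}$$

Put
$$\beta=\max\Big(b,\ r,\ \frac L{Nbw}\Big),$$
and split $I$ into $m=\lceil r_i|I|/\beta\rceil$ equal windows $J$. On $J\cap[0,t_1]$, the function $Y_i-\bar X_i$ stays within $r_i|J|\le\beta$ of a constant $a_J$. So each $j$ that contributes in $J$ satisfies $z_j\in\mathcal T(z_i,a_J,J,3\beta,w)$. By (R3) and Lemma 4(c), it contributes a time $O(\min(|J|,b/w))$.

We claim that
$$\beta^2(\beta+w|J|)\min(|J|,b/w)\le2\beta^2b|J|.$$
This is clear if $\beta=b$. Otherwise (10) gives $\beta\le\max(r,r_i)\le w/L$. Hence $\beta/w\le\min(|I|,\beta/(2r_i))\le|J|$, and the claim follows again.

By Lemma 6, the terms under consideration sum to at most a constant times
$$\min(w^3,\pi(r))\,\beta^2b|I|+\frac{mb}{Nw}\log^2N.\tag{11}$$
By (10) and the definition of $\beta$,
$$\frac{mb}{Nw}\le\frac b{Nw}+\frac{Tr_ib}{Nw\beta}\lesssim\frac{b^2r_i}L.$$

If $\beta=L/(Nbw)$, the first term of (11) is $O(L^2/(N^2b))$. This is $O(b^2r_i/L)$, because $N^2h^4\ge L^3$. In the remaining case $\beta=\max(b,r)$. Summing over $w$ and using $\sum_w\min(w^3,\pi(r))\lesssim\tilde\pi(r)$ finishes the proof. ∎

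## 5. The field of one charge

Extend $F_\varepsilon$ to $t<0$ by $F_\varepsilon(t)=(1+t)_+F_\varepsilon(0)$, and extend the characteristics accordingly. For $z\in\Omega$, the function $\dot{\bar\xi}(\cdot\,;z)$ is then bounded and Lipschitz on $(-\infty,T]$, and vanishes for $t\le-1$.

A *world line* is a curve $Z=(X,\xi)$ on $(-\infty,t_1]$, with $0\le t_1\le T$, such that $\xi$ is continuous and piecewise $C^1$, and
$$\dot X=v(\xi),\qquad \dot\xi=0\ \text{ for }t\le-1,\qquad |X(0)|,\ |\xi|,\ |\dot\xi|\le C_1 .$$
We fix $C_1=C_1(C_0,T)$ large enough for these bounds to hold on $[-1,T]$ for any particle that starts in $\Omega$ and moves in a field of size at most $C_0+1$. All speeds are then at most some $v_0<1$.

For $y\ne0$, define the retardation $\ell>0$ and the unit vector $n$ by
$$\ell n=y+X(t)-X(t-\ell).$$
They are uniquely determined, and $\ell\asymp|y|$. The Liénard–Wiechert field at $(t,X(t)+y)$ is [J, §14.1]
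$$E=\frac{(1-|v|^2)(n-v)}{4\pi\ell^2(1-n\cdot v)^3}+\frac{n\times((n-v)\times\dot v)}{4\pi\ell(1-n\cdot v)^3},\qquad B=n\times E,$$
with $v,\dot v$ evaluated at $t-\ell$. We write it as
$$\mathcal L[Z](t,y)=\ell^{-2}\,\mathsf a(n,\xi(t-\ell))+\ell^{-1}\,\mathsf b(n,\xi(t-\ell))\,\dot\xi(t-\ell),$$
where $\mathsf a$ and $\mathsf b$ are smooth. Put
$$K[Z]=\theta_\varepsilon*_y\mathcal L[Z],\qquad W[Z](t,x)=K[Z](t,x-X(t)).$$
Then $W[Z]$ has sources $(1,v(\xi))\theta_\varepsilon(x-X)$.

For constant momentum $\zeta$, with $v=v(\zeta)$, the field $\mathcal L$ is the boosted Coulomb field
$$E=\frac{(1-|v|^2)\,y}{4\pi(|y|^2-|v\times y|^2)^{3/2}},\qquad B=v\times E.$$
Its smoothed version $K_\zeta(y)$ is odd in $y$, and $|K_\zeta(y)|\lesssim(|y|+\varepsilon)^{-2}$. Here and below we use $\theta_\varepsilon*|\cdot|^{-p}\lesssim(|\cdot|+\varepsilon)^{-p}$ for $0<p\le2$.

**Lemma 9.** *Let $\bar Z=\bar Z(\cdot\,;z)$ with $z\in\Omega$, and $\bar K=K[\bar Z]$. Let $Z$ be a world line equal to $\bar Z$ at negative times, and let $0\le t\le t_1$.*

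*(a) We have $|\bar K|\lesssim(|y|+\varepsilon)^{-2}$ and $|\nabla^m\bar K|\lesssim\varepsilon^{1-m}(|y|+\varepsilon)^{-3}$ for $1\le m\le3$. Consequently*
$$|\bar K(t,y)-\bar K(t,y')|\lesssim\sum_{\eta\in\{y,y'\}}\min\Big(1,\frac{|y-y'|}{|\eta|+\varepsilon}\Big)\frac1{(|\eta|+\varepsilon)^2}.\tag{12}$$

*(b) With $\delta=\sup_{s\le t}|\xi-\bar\xi|(s)$,*
$$K[Z]=\bar K+\theta_\varepsilon*\mathcal Q+O\big(\delta(|y|+\varepsilon)^{-2}\big),\qquad \mathcal Q(t,y)=\ell^{-1}\mathsf b(n,\xi(t-\ell))\,(\dot\xi-\dot{\bar\xi})(t-\ell),$$
*where $\ell,n$ are those of $Z$.*

*(c) For $|\zeta|\le C_1$, we have $|K[Z](t,y)-K_\zeta(y)|\lesssim|\xi(t)-\zeta|\,\varepsilon^{-2}+\varepsilon^{-1}$.*

*Proof.* (a) We have $|\nabla_y\ell|\lesssim1$ and $|\nabla_yn|\lesssim1/\ell$. The acceleration term vanishes for $\ell\ge T+1$, and $\dot{\bar\xi}$ is Lipschitz. Hence $|\mathcal L[\bar Z]|\lesssim|y|^{-2}$ and $|\nabla\mathcal L[\bar Z]|\lesssim|y|^{-3}$. For $|y|\le4\varepsilon$ put all derivatives on $\theta_\varepsilon$; otherwise put one on $\mathcal L$.

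For (12), either bound the two values separately, or join $y$ to $y'$ by a path of length $O(|y-y'|)$ outside the ball of radius $\min(|y|,|y'|)$.

(b) Consider any two world lines $Z,Z'$ at the same $(t,y)$. The identity $\ell n=y+\int_{t-\ell}^tv(\xi)$ gives
$$|\ell-\ell'|\le|\ell n-\ell'n'|\le\ell\sup_{[t-\ell,t]}|\xi-\xi'|+v_0|\ell-\ell'|.$$
Therefore
$$\frac{|\ell-\ell'|}{|y|}+|n-n'|\lesssim\sup_{[t-\ell,t]}|\xi-\xi'|.\tag{13}$$

Take $Z'=\bar Z$. If $\ell,\ell'\ge T+1$, the retarded momenta agree and the accelerations vanish. Otherwise $|y|\lesssim1$, so $|\ell-\ell'|\lesssim\delta$, and $\bar\xi$ and $\dot{\bar\xi}$ change by $O(\delta)$ between the two retarded times. In both cases $|\mathcal L[Z]-\mathcal Q-\mathcal L[\bar Z]|\lesssim\delta|y|^{-2}$. Convolve with $\theta_\varepsilon$.

(c) Use (13) with $\xi'\equiv\zeta$. Its right side is $O(|\xi(t)-\zeta|+|y|)$. So the unsmoothed fields differ by $O(|\xi(t)-\zeta|\,|y|^{-2}+|y|^{-1})$, and we convolve again. ∎

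## 6. Fluctuations of the reference field

Write $\bar W_z=W[\bar Z(\cdot\,;z)]$ and $\bar W_j=\bar W_{z_j}$. Let $H_z$ be the source-free Maxwell field with the divergence-free initial value $\mathsf C_z-\bar W_z(0)$. Put
$$W_{\rm av}=\int\bar W_z\,f^{in}(z)\,dz,\qquad U=F_\varepsilon-W_{\rm av},\qquad D=\operatorname{Fl}(H).$$
The field $W_{\rm av}$ has the same sources as $F_\varepsilon$, so $U$ is source-free on $[0,T]$. By (H), Lemma 9(a) and the bound on the spatial density,
$$|U|\lesssim1,\qquad|\nabla U|\lesssim\log N.\tag{14}$$

**Lemma 10.** *W.h.p. the following hold for all $t\in[0,T]$.*

*(a) $\displaystyle\|\operatorname{Fl}(\bar W+H)(t)\|_\infty\lesssim\sqrt{\frac{\log N}{N\varepsilon}}+\frac{\log N}{N\varepsilon^2}$.*

*(b) For every world line defined up to time $t$, $\displaystyle\Big|\int_0^t\Lambda(\xi)D(s,X)\,ds\Big|\lesssim N^{-1/2}\log^2N$.*

*(c) For every $i$, $\displaystyle\Big|\int_0^t\Lambda(\bar\xi_i)\Big[\frac1N\sum_{j\notin G(i)}\bar W_j-W_{\rm av}\Big](s,\bar X_i)\,ds\Big|\lesssim\frac{r_i\log N}L$.*

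*Proof.* (a) Let $M_t$ be the mean over spheres of radius $t$. With $H^0=H_z(0)$ and $H^1=\partial_tH_z(0)$, Kirchhoff's formula reads
$$H_z=\partial_t(tM_tH^0)+tM_tH^1.$$
Let $\varrho$ be the distance from $x$ to the position component of $z$, and let $\phi=(\varrho+\varepsilon)^{-1}$. Lemma 9(a), the same bounds for $\mathsf C_z$, and Maxwell's equations give $|H^0|\lesssim\phi^2$ and $|\nabla H^0|+|H^1|\lesssim\phi^3$. Each further derivative costs a factor $\varepsilon^{-1}$.

For radial functions, $M_tg=\frac1{2t\varrho}\int_{|\varrho-t|}^{\varrho+t}g(s)s\,ds$. This formula and Newton's theorem give
$$M_t\phi^2+tM_t\phi^3\lesssim\frac{\phi}{|\varrho-t|+\varepsilon},\qquad tM_t\phi^2+|\cdot|^{-1}*\phi^3\lesssim\phi\log(2+\varrho/\varepsilon).\tag{15}$$
In particular $|H_z|\lesssim\phi/(|\varrho-t|+\varepsilon)$.

Thus, at fixed $(t,x)$, both $H_z$ and $\bar W_z$ are $O(\varepsilon^{-2})$ and have second moment $O(\varepsilon^{-1})$ in $z$. Their Lipschitz constants in $(t,x)$ are polynomial in $N$, and both are $O(N^{-2})$ for $|x|\ge N$. Bernstein's inequality on a polynomially fine net proves (a).

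(b) We write $H_z$ as a derivative in a timelike direction, in the spirit of [GS, BGP]. For $|v|\le v_0$ put
$$\Gamma_vg(t,x)=-\frac1{4\pi}\int_{|y|>t}\frac{g(x-y)\,dy}{\sqrt{(t-v\cdot y)^2+(1-|v|^2)(|y|^2-t^2)}} .$$
By homogeneity and compactness, the radicand is comparable to $|y|^2$ on $|y|\ge t$. So the kernel and its $v$-derivatives are $O(1/|y|)$.

For $g\in C_c^\infty$, the operator $tM_t$ has kernel $\frac1{2\pi}\delta(|y|^2-t^2)$. The equation $|y+sv|^2=(t+s)^2$ has a positive root exactly when $|y|>t$, and integration in $s$ gives
$$\Gamma_vg(t,x)=-\int_0^\infty(t+s)\,M_{t+s}g(x+sv)\,ds.$$
Hence $(\partial_t+v\cdot\nabla)\Gamma_vg=tM_tg$. By truncation, this last identity extends to smooth $g$ with $|g|+|\nabla g|=O(|x|^{-3})$. Therefore
$$\Psi_z(t,x,v):=tM_tH^0+\Gamma_v(H^1-v\cdot\nabla H^0)\quad\text{satisfies}\quad(\partial_t+v\cdot\nabla_x)\Psi_z=H_z.$$

For $|x|\le C_1+T$, (15) gives $|\Psi_z|+|\nabla_v\Psi_z|\lesssim\phi\log N$. This is $O(\varepsilon^{-1}\log N)$ and has second moment $O(\log^2N)$. The Lipschitz constants in $(t,x,v)$ are again polynomial in $N$. So w.h.p., uniformly in these variables,
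$$|\operatorname{Fl}(\Psi)|+|\nabla_v\operatorname{Fl}(\Psi)|\lesssim N^{-1/2}\log^2N.$$
Along a world line $|\dot\xi|\le C_1$, and hence
$$\frac d{ds}\Big[\Lambda(\xi)\operatorname{Fl}(\Psi)(s,X,v(\xi))\Big]=\Lambda(\xi)D(s,X)+O(N^{-1/2}\log^2N).$$
Integrating proves (b).

(c) Put
$$\psi_t(z,z')=\int_0^t\Lambda(\bar\xi(s;z))\,\bar W_{z'}(s,\bar X(s;z))\,ds,\qquad\kappa(z,z')=(d(z,z')+h)\,|z-z'|.$$
Lemmas 9(a) and 4(c), summed over dyadic distances, give $|\psi_t|\lesssim1/\kappa$. Lemma 4(b), summed over shells in $d+h$ and $|z-z'|$, gives $\int\kappa^{-2}f^{in}(z')\,dz'\lesssim\log N$.

For a level $r$, let $\psi_t^r=\psi_t\mathbf 1_{\{Nr\kappa\ge L\}}$. Then $|\psi^r_t|\lesssim Nr/L$, its second moment in $z'$ is $O(\log N)$, and
$$\int|\psi_t-\psi_t^r|\,f^{in}(z')\,dz'\lesssim\frac{L\log N}{Nr}\le\frac{r\log N}L .$$
Apply Bernstein's inequality conditionally on $z_i$, on a polynomially fine net in $t$. W.h.p., for all $i,r,t$,
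$$\Big|\frac1N\sum_{j\ne i}\psi^r_t(z_i,z_j)-\int\psi_t(z_i,z')f^{in}(z')\,dz'\Big|\lesssim\frac{\log N}{\sqrt N}+\frac{r\log N}L\lesssim\frac{r\log N}L.$$
Now take $r=r_i$. By (R4) with $b=d_{ij}+h$, the truncation does not affect the terms with $j\notin G(i)$. The other terms contribute $O(kr_i/L)$. ∎

## 7. Proof of Theorem 1

We work on the events of Lemmas 5, 6 and 10. For large $N$ their intersection has probability at least $1-N^{-A}$.

Let $t_1\in[0,T]$ be the largest time such that, for all $i$ and all $t\in[0,t_1]$,
$$|\xi_i-\bar\xi_i|(t)\le r_i\omega(t),\qquad|F^N-F_\varepsilon|(t,X_i(t))\le1.\tag{16}$$
These inequalities hold at $t=0$ by Lemma 10(a). We will improve both by a factor $o(1)$. Continuity then gives $t_1=T$.

On $[0,t_1]$ we have $|X_i-\bar X_i|\le r_i\omega/\lambda$, and the $X_i$ are admissible. Extended by $\bar Z_i$ to negative times, the $Z_i$ are world lines. Let $W_j,\bar K_j,\mathcal Q_j$ be the corresponding objects of §5. Then
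$$F^N=U+D+\frac1N\sum_jW_j=F_\varepsilon+\operatorname{Fl}(\bar W+H)+\frac1N\sum_j(W_j-\bar W_j),\tag{17}$$
because these fields have the same sources and the same initial value.

### Step 1. The field

Let $\mu\ge1$ be a constant, and put
$$e_\mu=\sup_{0\le s\le t_1}e^{-\mu s}\|F^N(s)-F_\varepsilon(s)\|_\infty.$$
This is finite for fixed $N$ and $\varepsilon$. By (H) and (16), $|\dot\xi_j-\dot{\bar\xi}_j|(s)\lesssim r_j+e_\mu e^{\mu s}$ for $s\ge0$, and the difference vanishes for $s<0$. Since $e^{-\mu\ell}\le1/(\mu\ell)$,
$$|\mathcal Q_j(t,y)|\lesssim\big(r_j+\mu^{-1}e_\mu e^{\mu t}\big)|y|^{-2},$$
with a constant independent of $\mu$.

Estimate $W_j-\bar W_j$ in (17) by this bound, Lemma 9(b) and (12). Lemmas 7 and 10(a) then give $e_\mu\lesssim\mathcal E+e_\mu/\mu$, where
$$\mathcal E=h\log N+\sqrt{\frac{\log N}{N\varepsilon}}+\frac{\log^2N}{N\varepsilon^2}.$$
Fixing $\mu$ large, we obtain
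$$\sup_{t\le t_1}\|F^N(t)-F_\varepsilon(t)\|_\infty\lesssim\mathcal E=o(1).\tag{18}$$

### Step 2. Forces from outside the group

We show that, for $t\le t_1$,
$$\xi_i(t)-\bar\xi_i(t)=\frac1N\sum_{j\in G(i)}\int_0^t\Lambda(\xi_i)W_j(s,X_i)\,ds+O\big(\lambda^{-1/2}r_i\omega(t)\big).\tag{19}$$
By (17) and $F_\varepsilon=U+W_{\rm av}$, the remainder is a sum of four terms. Two are the integrals in Lemma 10(b) and (c), which satisfy the required bound by (5) and (6).

The third term is
$$\int_0^t\big[\Lambda(\xi_i)U(s,X_i)-\Lambda(\bar\xi_i)U(s,\bar X_i)\big]ds.$$
By (14) it is $O((\lambda^{-1}+\lambda^{-2}\log N)\,r_i\omega(t))$. This suffices, since $\lambda^{-2}\log N=\lambda^{-1/2}$.

The fourth term is
$$\mathcal I=\frac1N\sum_{j\notin G(i)}\int_0^t\big[\Lambda(\xi_i)W_j(s,X_i)-\Lambda(\bar\xi_i)\bar W_j(s,\bar X_i)\big]ds .$$
We expand $W_j$ by Lemma 9(b), and treat $\mathcal Q_j$ first.

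Fix $y\in\operatorname{supp}\theta_\varepsilon$ not on the curve $X_{ij}$; this excludes a null set. Let $\ell(s),n(s)$ be the retardation and direction for $Z_j$ at $(s,X_{ij}(s)-y)$, and put $\tau=s-\ell$. Differentiating $s-\tau=|X_i(s)-y-X_j(\tau)|$ gives
$$\dot\tau=\frac{1-n\cdot v(\xi_i(s))}{1-n\cdot v(\xi_j(\tau))}\asymp1.$$
Therefore
$$\Lambda(\xi_i)\mathcal Q_j(s,X_{ij}-y)=\mathsf m(s)\,\frac d{ds}\big[(\xi_j-\bar\xi_j)(\tau(s))\big],\qquad\mathsf m=\frac{\Lambda(\xi_i)\,\mathsf b(n,\xi_j(\tau))}{\ell\,\dot\tau}.$$

The accelerations are bounded, $\ell+|\dot\ell|\lesssim1$ and $|\dot n|\lesssim1/\ell$. Hence $|\mathsf m|\lesssim\ell^{-1}$ and $|\dot{\mathsf m}|\lesssim\ell^{-2}$. Integrate by parts in $s$. The boundary term at $0$ vanishes because $\tau(0)<0$. The one at $t$ is at most a constant times
$$r_j\omega(t)\,e^{-\lambda\ell}\ell^{-1}\le\lambda^{-1/2}r_j\omega(t)\,\ell^{-3/2}.$$
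Averaging in $y$ gives
$$\Big|\int_0^t\Lambda(\xi_i)(\theta_\varepsilon*\mathcal Q_j)(s,X_{ij})\,ds\Big|\lesssim\frac{\lambda^{-1/2}r_j\omega(t)}{(|X_{ij}(t)|+\varepsilon)^{3/2}}+\int_0^t\frac{r_j\omega(s)\,ds}{(|X_{ij}|+\varepsilon)^2}.$$

We sum the boundary terms by Lemma 7. For the rest of $\mathcal I$ we use Lemma 9(a),(b), the bound $|\Lambda(\xi_i)-\Lambda(\bar\xi_i)|\lesssim r_i\omega$, and $\varepsilon\ge h$. This yields
$$|\mathcal I|\lesssim\lambda^{-1/2}h\omega(t)+\sum_{Y\in\{X,\bar X\}}\frac1N\sum_{j\notin G(i)}\int_0^t\Phi_{r_j}\big(s,|Y_{ij}(s)|+h\big)\,ds,$$
where
$$\Phi_r(s,b)=b^{-2}\min\Big\{1,\ (r_i+r)\,\omega(s)\Big(1+\frac1{\lambda b}\Big)\Big\}.$$

Decompose by levels $r$, dyadic distances $b\lesssim1$, and blocks $I$ meeting $[0,t]$, and apply Lemma 8. These blocks satisfy $\sum_I|I|\sup_I\omega\lesssim\omega(t)/\lambda$. There are three kinds of contribution.

* Since $\Phi_r\le b^{-2}$, the error terms of Lemma 8 total $O(r_iL^{-1}\log^5N)$.
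* The main terms with $r=h$ total at most a constant times
$$\frac{r_i\omega(t)}\lambda\sum_b\Big(b+\frac1\lambda\Big)\lesssim\lambda^{-1/2}r_i\omega(t).$$
* For $r>h$, use $\Phi_r\le b^{-2}$ when $b\le r$, and $\Phi_r\lesssim(r_i+r)b^{-3}$ when $b>r$. In both cases $\Phi_r\,\pi(r)\max(b,r)^2b\lesssim r_i/(Nh^2)$. These main terms total $O(r_i\log^2N/(Nh^2))$.

By (5) and (6), this proves (19).

### Step 3. Forces inside the group

Let $G$ be a group and $r$ its level. Choose $i_0\in G$ and put $\zeta=\bar\xi_{i_0}$. By (R2) and (16), $|\xi_j-\zeta|\lesssim r$ for $j\in G$. For $i\in G$ define
$$p_i(t)=\frac1N\sum_{j\in G}\int_0^t\Lambda(\zeta(s))\,K_{\zeta(s)}(X_{ij}(s))\,ds .$$
By Lemma 9(c), this differs from the sum in (19) by $O(r/(Nh^2))$. Hence
$$\xi_i-\bar\xi_i=p_i+O(\lambda^{-1/2}r\omega)\qquad\text{on }[0,t_1].\tag{20}$$
Since $K_\zeta$ is odd, the pair forces defining the $p_i$ are antisymmetric in $i,j$. In particular $p_i=0$ if $G=\{i\}$.

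Now let $g=|G|\ge2$. Fix $t\le t_1$ and put $\nu=\lambda^{-1/4}r\omega(t)$. We will prove
$$|p_i(t)|\le2k\nu.\tag{21}$$

Fix a unit vector $e$ and set $y_{ij}=e\cdot(\nabla v(\zeta))^{-1}X_{ij}$ for $i,j\in G$. The inverse matrix and its time derivative are bounded. By (R2), on $[0,t]$ we have
$$|\bar\xi_i-\bar\xi_j|\lesssim r/L=o(\nu),\qquad|X_{ij}|\lesssim r/L+r\omega(t)/\lambda=o(\nu).$$
Also $\dot X_{ij}=\nabla v(\zeta)(\xi_i-\xi_j)+O(r^2)$, and $r^2=o(\nu)$. Together with (20), this gives
$$\dot y_{ij}=e\cdot(p_i-p_j)+o(\nu),\qquad|y_{ij}|\lesssim|X_{ij}|\qquad\text{on }[0,t].\tag{22}$$

For $S\subset G$ let $P_S=\sum_{i\in S}e\cdot p_i$, and put $c_m=2\nu m(g-m)$. Then $P_\emptyset=P_G=0=c_0=c_g$. We claim that $P_S<c_{|S|}$ on $[0,t]$ for every nonempty proper subset $S$.

Suppose not. Let $s_1$ be the first time at which equality holds for some such $S$, and put $m=|S|$. Since $P_S(0)=0$, there is a last time $s_0<s_1$ with $P_S(s_0)=c_m-\nu$. On $[s_0,s_1]$, for $i\in S$ and $j\in G\setminus S$,
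$$e\cdot(p_i-p_j)=2P_S-P_{S\setminus\{i\}}-P_{S\cup\{j\}}\ge2(c_m-\nu)-c_{m-1}-c_{m+1}=2\nu.$$
By (22), $\dot y_{ij}\ge\nu$ on this interval. The forces internal to $S$ cancel in $P_S$, so
$$\nu=P_S(s_1)-P_S(s_0)\lesssim\frac1N\sum_{i\in S,\ j\in G\setminus S}\int_{s_0}^{s_1}\frac{ds}{(|y_{ij}|+h)^2}\lesssim\frac1{Nh\nu}.$$
But $r\ge r_*$, so (5) and (6) give $Nh\nu^2\ge L^2\lambda^{-1/2}\omega(0)^2\to\infty$. This contradiction proves the claim. Taking $S=\{i\}$ and varying $e$ gives (21).

### Step 4. Conclusion

By (20) and (21), $|\xi_i-\bar\xi_i|\lesssim\lambda^{-1/4}r_i\omega$ on $[0,t_1]$. Together with (18), this improves (16). So $t_1=T$ and
$$\sup_{0\le t\le T}|Z_i-\bar Z_i|\le r_i\le N^{-1/4}.$$

Lemma 7 bounds the root-mean-square error by $Ch$, and (18) bounds the field error. Running the argument with $\min(\sigma/2,1/10)$ in place of $\sigma$ absorbs the constant and the logarithm multiplying $h$. This gives (2) and (3).

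Since the reference flow is Lipschitz,
$$\operatorname{dist}(f^N(t),f_\varepsilon(t))\le N^{-1/4}+C\operatorname{dist}(f^N(0),f^{in}).$$
For small $c$, any $N$ balls of radius $cN^{-1/6}$ carry at most half the mass of $f^{in}$. Hence $\operatorname{dist}(f^N(0),f^{in})\gtrsim N^{-1/6}$, and (4) follows. ∎

## 8. Proof of Theorem 2

Constants may now depend on $(f,F)$. By Kirchhoff's formula, all derivatives of $F$ are bounded on $[0,T]\times\mathbb R^3$. Since $\theta_\varepsilon$ is even,
$$\|\theta_\varepsilon*F-F\|_{W^{5,\infty}}\lesssim\varepsilon^2.$$

Put $g=f_\varepsilon-f$ and $\mathcal G=F_\varepsilon-\theta_\varepsilon*F$. Both are smooth and compactly supported, and both vanish initially. The field $\mathcal G$ has sources $\theta_\varepsilon*\int(1,v)g\,d\xi$, and
$$\partial_tg+v\cdot\nabla_xg+\Lambda F_\varepsilon\cdot\nabla_\xi g=-\Lambda(\mathcal G+\theta_\varepsilon*F-F)\cdot\nabla_\xi f .$$

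Let $a(t)=\|g(t)\|_{H^5(\mathbb R^6)}+\|\mathcal G(t)\|_{H^5(\mathbb R^3)}$. As long as $a\le1$, the field $F_\varepsilon$ is uniformly bounded. So $g$ is supported in a fixed compact set, near which the divergence-free vector field $(v,\Lambda F_\varepsilon)$ is bounded in $H^5$.

Since $H^5(\mathbb R^6)\subset W^{1,\infty}$, the standard $H^5$ energy estimates for transport and for Maxwell's equations give
$$a(t)\lesssim\int_0^t\big(a(s)+\varepsilon^2\big)\,ds.$$
By Gronwall's lemma and continuity, there is $\varepsilon_0>0$ such that $a\lesssim\varepsilon^2$ on $[0,T]$ for $\varepsilon\le\varepsilon_0$. For $\varepsilon_0\le\varepsilon\le1$, the bound $\|g\|_{L^1}\le2$ gives directly $\|\mathcal G\|_{H^5}\le2T\|\theta_\varepsilon\|_{H^5}\lesssim1$.

Thus, for all $\varepsilon\in(0,1]$,
$$\sup_{0\le t\le T}\|F_\varepsilon(t)-F(t)\|_{W^{1,\infty}}\lesssim\varepsilon^2.$$
This gives (H). By Gronwall's lemma, the two families of characteristics differ by $O(\varepsilon^2)$, and hence $\operatorname{dist}(f_\varepsilon(t),f(t))\lesssim\varepsilon^2$. Theorem 1 and the triangle inequality finish the proof. ∎

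**Remark (Vlasov–Poisson).** Theorem 1 also holds for $\ddot X_i=\frac1N\sum_j\mathsf K(X_i-X_j)$, where $\mathsf K$ is odd and Lipschitz, with $|\mathsf K|\lesssim(|y|+\varepsilon)^{-2}$ and $|\nabla\mathsf K|\lesssim(|y|+\varepsilon)^{-3}$. Hypothesis (H) then refers to the mean force $F_\varepsilon=\mathsf K*\int f_\varepsilon\,d\xi$. In the proof, take $v(\xi)=\xi$, $\Lambda=\mathrm{Id}$, $K[Z]=K_\zeta=\mathsf K$ and $\mathcal Q=H=U=0$. For compactly supported data satisfying (H), this raises the exponent $5/12$ of [FP] to $1/2$, for either sign of the Coulomb force.
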